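\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\mr}{\mathbb{R}}
\newcommand{\ms}{\mathbb{S}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\dv}{\,\mathrm{d}v_g}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[First Betti number and $Q$-curvature]
{First Betti number and total $Q$-curvature on closed four-manifolds}
\author{Claude}
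\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gursky proved that a closed four-manifold with positive Yamabe constant $Y$ and $b_1\geq1$ has nonpositive total $Q$-curvature. We find the next threshold. If $b_1\geq2$, then
\[
\int_MQ_g\dv<-\frac{Y^2}{24},
\]
and the constant is optimal. As an application, we obtain a sharp negative upper bound for the renormalized volume of Poincar\'e--Einstein four-manifolds with $b_1\geq2$ and conformal infinity of positive Yamabe constant.
\end{abstract}

\maketitle

\section{Introduction}

On a closed oriented surface, the Gauss--Bonnet formula reads
\[
\int_{M^2}K_g\dv=2\pi\bigl(2-b_1(M^2)\bigr).
\]
Thus every handle lowers the total curvature by the same amount. This paper concerns the corresponding phenomenon in four-dimensional conformal geometry.

On a four-manifold, the role of $K_g$ is played by Branson's $Q$-curvature
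\begin{equation}\label{eq:Q}
Q_g=-\frac16\Delta_gR_g+\frac1{24}R_g^2-\frac12|E_g|^2,
\end{equation}
where $R_g$ is the scalar curvature and $E_g$ is the trace-free Ricci tensor. It transforms according to
\begin{equation}\label{eq:law}
e^{4w}Q_{e^{2w}g}=Q_g+\Div\Bigl(\ud\Delta_gw+2\Ric_g(\nabla w,\cdot)-\frac23R_g\,\ud w\Bigr).
\end{equation}
If $M$ is closed, the integral of $Q_g$ is therefore a conformal invariant. The Chern--Gauss--Bonnet formula
\begin{equation}\label{eq:CGB}
\int_MQ_g\dv=8\pi^2\chi(M)-\frac14\int_M|W_g|^2\dv
\end{equation}
does not relate it to $b_1$ alone, since both $b_2$ and the Weyl tensor $W_g$ intervene. Such a relation appears when the Yamabe constant
\begin{equation}\label{eq:Y}
Y=Y(M,[g])=\inf_{\varphi\neq0}\frac{\int_M(6|\ud\varphi|^2+R_g\varphi^2)\dv}{\|\varphi\|_{L^4}^2}
\end{equation}
is positive.

Evaluating \eqref{eq:Q} at a Yamabe metric gives $\int_MQ_g\dv\leq Y^2/24$, with equality for Einstein metrics. Gursky \cite{Gursky} discovered that
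\begin{equation}\label{eq:Gursky}
Y>0,\quad b_1(M)\geq1\quad\Longrightarrow\quad\int_MQ_g\dv\leq0,
\end{equation}
with equality only for conformal quotients of $\mr\times\ms^3$. Chang, Gursky and Yang \cite{CGY} later showed that a class with $Y>0$ and positive total $Q$-curvature contains a metric of positive Ricci curvature. Bour and Carron \cite{BC} reproved \eqref{eq:Gursky} and extended it to higher dimensions. Another proof was recently given by Wang and Wei \cite{WW}.

For negative total $Q$-curvature, Gursky, Kelleher and Streets \cite[Theorem 1.4]{GKS} used a Cwikel--Lieb--Rozenblum estimate to prove
\begin{equation}\label{eq:GKS}
b_1(M)\leq9e^2\Bigl(1-\frac{24}{Y^2}\int_MQ_g\dv\Bigr).
\end{equation}
The optimal form of such an estimate is described by the numbers
\[
\mu_k=\sup\Bigl\{\frac1{Y^2}\int_MQ_g\dv:\ M^4\text{ closed},\ Y>0,\ b_1(M)\geq k\Bigr\}.
\]
The results above give $\mu_0=1/24$ and $\mu_1=0$. As far as we know, no further value has been determined. Inequality \eqref{eq:GKS} improves on $\mu_k\leq0$ only for $k\geq67$, so it leaves open whether a second independent cohomology class lowers the total $Q$-curvature by a definite amount. Our main theorem shows that it does, and that $\mu_2=-1/24$.

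All manifolds below are smooth and connected. They need not be orientable.

\begin{theorem}\label{thm:main}
Let $(M^4,g)$ be a closed four-manifold with $Y(M,[g])>0$. Suppose that $b_1(M)\geq2$ or, more generally, that $b_1(M)\geq1$ and some finite cover of $M$ has first Betti number at least two. Then
\begin{equation}\label{eq:main}
\int_MQ_g\dv<-\frac1{24}Y(M,[g])^2.
\end{equation}
The constant $1/24$ cannot be increased, even on $(\ms^1\times\ms^3)\#(\ms^1\times\ms^3)$.
\end{theorem}

In the second case of the theorem, the constant does not depend on the degree of the cover.

Gursky's theorem can be stated as a pinching result: $b_1(M)=0$ whenever $Y>0$ and $\int_M|E_g|^2\dv<Y^2/12$. In this form, the next threshold is exactly twice the first.

\begin{corollary}\label{cor:pinch}
Let $(M^4,g)$ be closed with $Y>0$ and
\[
\int_M|E_g|^2\dv\leq\frac16Y^2.
\]
Then either $b_1(M)=0$, or every finite cover of $M$, including $M$ itself, has $b_1=1$. The constant $1/6$ is optimal.
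\end{corollary}

Our second theorem concerns Poincar\'e--Einstein manifolds. By this we mean the interior $X^4$ of a compact manifold with connected boundary, with a metric $g_+$ such that $\Ric_{g_+}=-3g_+$ and $r^2g_+$ extends to a smooth metric on $\overline X$ for a boundary defining function $r$. Let $V(X,g_+)$ be its renormalized volume \cite{Graham}, which equals $4\pi^2/3$ for hyperbolic space. When the conformal infinity has positive Yamabe constant $Y(\partial X)$, Chang, Qing and Yang \cite{CQY} showed that $V>0$ forces $b_1(X)=0$.

\begin{theorem}\label{thm:PE}
Let $(X^4,g_+)$ be a Poincar\'e--Einstein manifold with $Y(\partial X)>0$ and $b_1(X)\geq2$. Then
\begin{equation}\label{eq:PE}
V(X,g_+)\leq-\frac{4\pi^2}3\Bigl(\frac{Y(\partial X)}{Y(\ms^3)}\Bigr)^{3/2}.
\end{equation}
The constant $4\pi^2/3$ is optimal.
\end{theorem}

The proof of Theorem \ref{thm:main} uses the two cohomology classes in different ways. The first class produces a scalar-flat conformal metric $h$ on the universal cover, on which the deck group acts by homotheties. The $L^2$ Ricci energy of $h$ on a fundamental domain equals $-2\int_MQ_g\dv$. This structure is the one used by Wang and Wei \cite{WW} to prove \eqref{eq:Gursky}. The energy identity is a version without a pole of the Green function identity of Hang and Yang \cite{HY}, which Li \cite{Li} applied to scalar-flat metrics on open manifolds and their covers.

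The second class produces a closed one-form, to which we apply the Bochner formula of $h$ and the Yamabe inequality, in the manner of \cite{BC}. A harmonic form does not give the optimal constant. We use instead a form that is $p$-harmonic for $h$ with $p=5/2$. Since $h$ does not descend to $M$, its equation is not the Euler--Lagrange equation of the $p$-energy on $M$. We solve it with the Borsuk--Ulam theorem.

The paper is arranged as follows. Section \ref{sec:weyl} constructs the scalar-flat structure and derives two integral identities. Section \ref{sec:kato} proves a Kato-type inequality, and Section \ref{sec:forms} constructs the $5/2$-harmonic forms. In Section \ref{sec:estimate}, we combine them into an equivariant estimate with coefficients in a flat bundle. Section \ref{sec:examples} contains the examples that show sharpness. In Section \ref{sec:proof}, we deduce the results stated above and discuss the numbers $\mu_k$ for $k\geq3$, which we do not determine.

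\section{Scalar-flat Weyl structures}\label{sec:weyl}

In Sections \ref{sec:weyl}--\ref{sec:estimate}, we fix the following data:
\begin{itemize}
\item a closed four-manifold $(M,g)$ and a finite group $G$ acting on it by isometries;
\item a flat Euclidean vector bundle $F\to M$ of finite rank, to which the action lifts, preserving the metric and the connection.
\end{itemize}
The case $b_1(M)\geq2$ of Theorem \ref{thm:main} needs only the trivial group and $F=\mr$.

Let $Y_G$ be the infimum in \eqref{eq:Y} over $G$-invariant functions, and put $b_j^G(F)=\dim H^j(M;F)^G$. We assume that
\begin{equation}\label{eq:standing}
Y_G>0,\qquad b_1^G(\mr)\geq1.
\end{equation}
Norms, traces and derivatives refer to $g$ unless another metric is shown. We identify vectors with one-forms and write $\Div=\tr\nabla$ and $\Delta=\Div\ud$.

The next two lemmas are known; see \cite[Section 5]{WW}. We include their short proofs because we need the equivariant form.

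\begin{lemma}\label{lem:omega}
There is a smooth $G$-invariant one-form $\omega$, closed but not exact, such that
\begin{equation}\label{eq:riccati}
\Div\omega+|\omega|^2=\frac{R_g}6.
\end{equation}
\end{lemma}

\begin{proof}
Let $\theta\neq0$ be a $G$-invariant harmonic one-form, and set
\[
L_t\psi=-6\bigl(\Delta\psi+2t\ip{\theta}{\ud\psi}+t^2|\theta|^2\psi\bigr)+R_g\psi .
\]
By the Krein--Rutman theorem, $L_t$ has a real principal eigenvalue $\lambda(t)$ with a positive eigenfunction $\psi_t$, unique up to a constant factor. By uniqueness, $\psi_t$ is $G$-invariant. In particular, $Y_G>0$ gives $\lambda(0)>0$.

Looking at the extrema of $\psi_s/\psi_t$, we find
\[
\min_M\frac{L_s\psi_t}{\psi_t}\leq\lambda(s)\leq\max_M\frac{L_s\psi_t}{\psi_t}.
\]
Hence $\lambda$ is continuous. The form $\omega_t=t\theta+\ud\log\psi_t$ satisfies
\[
R_g-6\bigl(\Div\omega_t+|\omega_t|^2\bigr)=\lambda(t).
\]
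Integration gives $\lambda(t)\Vol(M)\leq\int_MR_g\dv-6t^2\|\theta\|_{L^2}^2$, which tends to $-\infty$. So $\lambda(t_0)=0$ for some $t_0>0$, and we take $\omega=\omega_{t_0}$.
\end{proof}

Write $\omega=\ud w$ locally and put $h=e^{2w}g$. Equation \eqref{eq:riccati} says that $R_h=0$. The metric $h$ is defined only up to a constant factor, but its Levi-Civita connection $D$ and its Ricci tensor $S=\Ric_h$ are defined on all of $M$. For a one-form $a$,
\begin{equation}\label{eq:D}
Da=\nabla a-\omega\otimes a-a\otimes\omega+\ip{\omega}{a}g .
\end{equation}
The tensor $S$ is trace-free.

\begin{lemma}\label{lem:energy}
We have
\[
\int_MQ_g\dv=-\frac12\int_M|S|^2\dv .
\]
\end{lemma}

\begin{proof}
Since $R_h=0$, formula \eqref{eq:Q} gives $e^{4w}Q_h=-\frac12|S|_g^2$. By \eqref{eq:law},
\[
-\frac12|S|^2=Q_g+\Div\Bigl(\ud\Div\omega+2\Ric_g(\omega,\cdot)-\frac23R_g\,\omega\Bigr).
\]
The one-form in parentheses is globally defined, so its divergence integrates to zero.
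\end{proof}

Let $a$ be a closed $F$-valued one-form of class $W^{1,2}$. In a local parallel orthonormal frame of $F$, its components $a^\alpha$ are ordinary closed one-forms. Set
\[
H^\alpha=Da^\alpha,\qquad\beta=\ud|a|-|a|\,\omega,
\]
where $|a|^2=\sum_\alpha|a^\alpha|^2$. Each $H^\alpha$ is symmetric. Where $a\neq0$, put $c^\alpha=a^\alpha/|a|$. Then \eqref{eq:D} gives
\begin{equation}\label{eq:trace}
\tr H^\alpha=\Div a^\alpha+2\ip{\omega}{a^\alpha},\qquad
\beta=\sum_\alpha H^\alpha(c^\alpha,\cdot).
\end{equation}
Almost everywhere on $\{a=0\}$, the tensors $\nabla a$, $H^\alpha$ and $\beta$ vanish.

\begin{lemma}\label{lem:bochner}
With this notation,
\begin{gather}
\int_M\sum_\alpha\Bigl(|H^\alpha|^2-(\tr H^\alpha)^2+S(a^\alpha,a^\alpha)\Bigr)\dv=0,\label{eq:bochner}\\
6\int_M|\beta|^2\dv=\int_M\bigl(6\,|\ud|a||^2+R_g|a|^2\bigr)\dv.\label{eq:beta}
\end{gather}
\end{lemma}

\begin{proof}
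By the Hodge decomposition, smooth closed forms are dense among closed forms in $W^{1,2}$. It is therefore enough to prove \eqref{eq:bochner} for smooth $a$. Consider the globally defined one-form
\[
\zeta=\sum_\alpha\bigl(H^\alpha(a^\alpha,\cdot)-(\tr H^\alpha)a^\alpha\bigr).
\]
If the contractions are taken with $h$ in place of $g$, the result is $e^{-2w}\zeta$. Since $a^\alpha$ is closed, the Ricci identity for $h$ gives
\[
\Div_h(e^{-2w}\zeta)
=\sum_\alpha\Bigl(|H^\alpha|_h^2-(\tr_hH^\alpha)^2
+S\bigl((a^\alpha)^{\sharp_h},(a^\alpha)^{\sharp_h}\bigr)\Bigr).
\]
The right-hand side is $e^{-4w}$ times the integrand in \eqref{eq:bochner}. In dimension four, the left-hand side equals $e^{-4w}\Div_g\zeta$. This proves \eqref{eq:bochner}.

For \eqref{eq:beta}, expand the square and integrate by parts:
\[
\int_M|\beta|^2\dv=\int_M\Bigl(|\ud|a||^2+(\Div\omega+|\omega|^2)|a|^2\Bigr)\dv .
\]
Now apply \eqref{eq:riccati}.
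\end{proof}

\section{A Kato-type inequality}\label{sec:kato}

Refined Kato inequalities were proved for $p$-harmonic functions in \cite{CCW} and for $p$-harmonic maps in \cite{GMM}. We need a variant in which the squared trace is subtracted, as it is in \eqref{eq:bochner}.

\begin{lemma}\label{lem:kato}
Let $c^\alpha\in\mr^4$ be finitely many vectors with $\sum_\alpha|c^\alpha|^2=1$. Let $H^\alpha$ be symmetric $4\times4$ matrices, and put $\beta=\sum_\alpha H^\alpha c^\alpha$. Suppose that
\begin{equation}\label{eq:constraint}
\tr H^\alpha=-\frac12\ip{\beta}{c^\alpha}\qquad\text{for all }\alpha.
\end{equation}
Then
\begin{equation}\label{eq:kato}
\sum_\alpha\bigl(|H^\alpha|^2-(\tr H^\alpha)^2\bigr)\geq\frac32|\beta|^2 .
\end{equation}
If equality holds, then for all $\alpha$,
\begin{equation}\label{eq:katoeq}
\beta\wedge c^\alpha=0,\qquad
H^\alpha=\frac32\,\beta\otimes c^\alpha-\frac12\ip{\beta}{c^\alpha}I .
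\end{equation}
\end{lemma}

\begin{proof}
If $\beta=0$, all the traces vanish and both assertions are clear. Otherwise, write $\beta=\gamma\nu$ with $\gamma>0$ and $|\nu|=1$. Put
\[
s^\alpha=\ip{\nu}{c^\alpha},\qquad\sigma=\sum_\alpha(s^\alpha)^2\in[0,1].
\]
By \eqref{eq:constraint}, we have $H^\alpha=\mathring H^\alpha-\frac18\gamma s^\alpha I$ with $\mathring H^\alpha$ trace-free. The trace-free matrices
\[
T^\alpha=\frac12(\nu\otimes c^\alpha+c^\alpha\otimes\nu)-\frac{s^\alpha}4I
\]
satisfy $\sum_\alpha|T^\alpha|^2=(2+\sigma)/4$. The identity $\gamma=\sum_\alpha H^\alpha(\nu,c^\alpha)$ becomes
\begin{equation}\label{eq:pair}
\sum_\alpha\ip{\mathring H^\alpha}{T^\alpha}=\gamma\Bigl(1+\frac\sigma8\Bigr).
\end{equation}
Hence, by the Cauchy--Schwarz inequality,
\begin{align*}
\sum_\alpha\bigl(|H^\alpha|^2-(\tr H^\alpha)^2\bigr)
&=\sum_\alpha|\mathring H^\alpha|^2-\frac3{16}\gamma^2\sigma\\
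&\geq\gamma^2\Bigl(\frac{(8+\sigma)^2}{16(2+\sigma)}-\frac{3\sigma}{16}\Bigr)\\
&=\gamma^2\Bigl(\frac32+\frac{(1-\sigma)(8+\sigma)}{8(2+\sigma)}\Bigr).
\end{align*}
This proves \eqref{eq:kato}.

Equality forces $\sigma=1$, that is, $c^\alpha=s^\alpha\nu$. It also forces $\mathring H^\alpha=\kappa T^\alpha$ with $\kappa$ independent of $\alpha$. From \eqref{eq:pair} we get $\kappa=3\gamma/2$, and \eqref{eq:katoeq} follows.
\end{proof}

\begin{remark}
For a real-valued $p$-harmonic form, the factor $1/2$ in \eqref{eq:constraint} is replaced by $p-2$. When $H=\operatorname{diag}(\gamma,\eta,\eta,\eta)$ and $c=e_1$, the left-hand side of \eqref{eq:kato} then equals
\[
\Bigl(1+\frac{(p-1)^2}3-(p-2)^2\Bigr)\gamma^2 .
\]
The coefficient is $4/3$ for harmonic forms, and it reaches its maximum $3/2$ at $p=5/2$. This explains our choice of exponent.
\end{remark}

\section{Twisted $5/2$-harmonic forms}\label{sec:forms}

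For an $F$-valued one-form $a$ of class $W^{1,2}$, define the section $N(a)$ of $F$ by
\begin{equation}\label{eq:N}
N(a)=\Div a+B_a(\nabla a)+\frac32\ip{\omega}{a}.
\end{equation}
Here, for $T\in T^*M\otimes T^*M\otimes F$, we set
\[
B_a(T)^\alpha=\frac12\sum_\delta T^\delta(c^\alpha,c^\delta)\quad\text{where }a\neq0,
\qquad B_a(T)=0\quad\text{where }a=0 .
\]
Thus $B_a(\nabla a)^\alpha=\frac12\ip{\ud|a|}{c^\alpha}$. For closed $a$, \eqref{eq:trace} gives
\begin{equation}\label{eq:Ntrace}
N(a)^\alpha=\tr H^\alpha+\frac12\ip{\beta}{c^\alpha}\qquad\text{where }a\neq0 .
\end{equation}
So $N(a)=0$ is exactly the constraint \eqref{eq:constraint}. Formally, it is the equation $\Div_h(|a|_h^{1/2}a)=0$.

We record three facts. First, two applications of the Cauchy--Schwarz inequality give the pointwise bound
\begin{equation}\label{eq:B}
|B_a(T)|\leq\frac12|T| .
\end{equation}
Second, if $a\in W^{1,2}$ and $a_k\to a$ in $L^2$, then
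\begin{equation}\label{eq:Bconv}
B_{a_k}(\nabla a)\longrightarrow B_a(\nabla a)\qquad\text{in }L^2 .
\end{equation}
Indeed, along any subsequence on which $a_k\to a$ almost everywhere, the convergence holds almost everywhere on $\{a\neq0\}$. Both sides vanish almost everywhere on $\{a=0\}$, and \eqref{eq:B} allows dominated convergence. It follows from \eqref{eq:B} and \eqref{eq:Bconv} that $N:W^{1,2}\to L^2$ is continuous. It is also odd.

Third, the Bochner formula of $g$ gives, for closed $a$,
\begin{equation}\label{eq:weitz}
\|\nabla a\|_{L^2}\leq\|\Div a\|_{L^2}+C\|a\|_{L^2}.
\end{equation}
Together, \eqref{eq:B} and \eqref{eq:weitz} provide an estimate of Cordes type \cite{Cordes}, on which the next proof rests.

\begin{proposition}\label{prop:exist}
If $b_1^G(F)>b_0^G(F)$, then there is a nonzero, closed, $G$-invariant, $F$-valued one-form $a\in W^{1,2}$ with $N(a)=0$ almost everywhere.
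\end{proposition}

\begin{proof}
Let $\mathcal V_k$ be the span of the $G$-invariant eigensections of $-\Delta$ on $F$ with eigenvalue at most $k$. Let $\mathcal H$ be the space of $G$-invariant harmonic $F$-valued one-forms, and set
\[
\mathcal Z_k=\mathcal H\oplus\ud\mathcal V_k .
\]
Then $\Div\mathcal Z_k\subset\mathcal V_k$, and
\[
\dim\mathcal Z_k=b_1^G(F)+\dim\mathcal V_k-b_0^G(F)>\dim\mathcal V_k .
\]
The composition of $N$ with the orthogonal projection onto $\mathcal V_k$ is an odd continuous map on the unit sphere of $\mathcal Z_k$. By the Borsuk--Ulam theorem, it has a zero. Thus there is $a_k\in\mathcal Z_k$ with
\begin{equation}\label{eq:galerkin}
\|a_k\|_{L^2}=1,\qquad N(a_k)\perp\mathcal V_k .
\end{equation}

Pair $N(a_k)$ with $\Div a_k\in\mathcal V_k$. By \eqref{eq:B} and \eqref{eq:weitz},
\[
\|\Div a_k\|_{L^2}\leq\frac12\|\nabla a_k\|_{L^2}+C\leq\frac12\|\Div a_k\|_{L^2}+C'.
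\]
Hence $(a_k)$ is bounded in $W^{1,2}$. Along a subsequence, it converges weakly in $W^{1,2}$ and strongly in $L^2$ to a closed $G$-invariant form $a$ with $\|a\|_{L^2}=1$.

We claim that the convergence is strong in $W^{1,2}$. Write $a=a_0+\ud f$, with $a_0\in\mathcal H$ and $f\in W^{2,2}$ invariant. Truncating the eigenfunction expansion of $f$, we obtain $\hat a_k\in\mathcal Z_k$ with $\hat a_k\to a$ in $W^{1,2}$. Put $e_k=a_k-\hat a_k\in\mathcal Z_k$. Then $e_k\to0$ weakly in $W^{1,2}$ and strongly in $L^2$. Moreover,
\[
N(a_k)=\Div e_k+B_{a_k}(\nabla e_k)+\Phi_k,
\]
where
\[
\Phi_k=\Div\hat a_k+B_{a_k}(\nabla\hat a_k)+\frac32\ip{\omega}{a_k}.
\]
By \eqref{eq:B} and \eqref{eq:Bconv}, $\Phi_k$ converges strongly in $L^2$. Its pairing with $\Div e_k$ therefore tends to zero. Since $\Div e_k\in\mathcal V_k$, we deduce from \eqref{eq:galerkin}, \eqref{eq:B} and \eqref{eq:weitz} that
\[
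\|\Div e_k\|_{L^2}^2\leq\frac12\|\nabla e_k\|_{L^2}\|\Div e_k\|_{L^2}+o(1)
\leq\frac12\|\Div e_k\|_{L^2}^2+o(1).
\]
So $\Div e_k\to0$ in $L^2$, and the claim follows from \eqref{eq:weitz}.

Consequently $N(a_k)\to N(a)$ in $L^2$, and $N(a)$ is orthogonal to every $\mathcal V_k$. Since $N(a)$ is $G$-invariant, it vanishes.
\end{proof}

\section{An estimate for the total $Q$-curvature}\label{sec:estimate}

\begin{theorem}\label{thm:general}
Assume \eqref{eq:standing} and $b_1^G(F)>b_0^G(F)$. Then
\[
\int_MQ_g\dv<-\frac1{24}Y_G^2 .
\]
\end{theorem}

\begin{proof}
Let $a$ be the form given by Proposition \ref{prop:exist}. The function $\varphi=|a|$ is nonzero, $G$-invariant and of class $W^{1,2}$. By \eqref{eq:trace} and \eqref{eq:Ntrace}, Lemma \ref{lem:kato} applies almost everywhere on $\{a\neq0\}$. Almost everywhere on $\{a=0\}$, both sides of \eqref{eq:kato} vanish.

Since $S$ is trace-free and the dimension is four, its eigenvalues are at least $-\frac{\sqrt3}2|S|$. Using Lemma \ref{lem:bochner}, we obtain
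\begin{equation}\label{eq:chain}
\begin{split}
\frac{Y_G}4\|\varphi\|_{L^4}^2
&\leq\frac14\int_M\bigl(6|\ud\varphi|^2+R_g\varphi^2\bigr)\dv
=\frac32\int_M|\beta|^2\dv\\
&\leq\int_M\sum_\alpha\bigl(|H^\alpha|^2-(\tr H^\alpha)^2\bigr)\dv\\
&=-\int_M\sum_\alpha S(a^\alpha,a^\alpha)\dv
\leq\frac{\sqrt3}2\|S\|_{L^2}\|\varphi\|_{L^4}^2 .
\end{split}
\end{equation}
Therefore $Y_G^2\leq12\|S\|_{L^2}^2$. By Lemma \ref{lem:energy}, this says
\[
\int_MQ_g\dv\leq-\frac1{24}Y_G^2 .
\]

Suppose that equality holds. Then every inequality in \eqref{eq:chain} is an equality. In particular, $\varphi$ attains $Y_G$. Averaging test functions over $G$, we see that $\varphi$ is a weak solution of
\[
-6\Delta\varphi+R_g\varphi=\Lambda\varphi^3
\]
for a constant $\Lambda>0$. By Trudinger's regularity theorem \cite{Trudinger} and the strong maximum principle, $\varphi$ is smooth and positive.

Equality also holds almost everywhere in Lemma \ref{lem:kato}. With $\tilde\omega=\omega-\ud\log\varphi=-\beta/\varphi$, the relations \eqref{eq:katoeq} read
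\begin{equation}\label{eq:rigid}
\tilde\omega\wedge a^\alpha=0,\qquad
Da^\alpha=-\frac32\,\tilde\omega\otimes a^\alpha+\frac12\ip{\tilde\omega}{a^\alpha}g .
\end{equation}
Replace $(g,\omega)$ by $(\varphi^2g,\tilde\omega)$. This does not change the local metrics $h$, so \eqref{eq:riccati} and \eqref{eq:D} remain valid. The last term in \eqref{eq:rigid} is conformally invariant. We may therefore assume that $|a|\equiv1$, $R_g=\Lambda>0$ and $\tilde\omega=\omega$. Then \eqref{eq:D} and \eqref{eq:rigid} give
\begin{equation}\label{eq:nablaa}
\nabla a^\alpha=\frac12\bigl(\omega\otimes a^\alpha-\ip{\omega}{a^\alpha}g\bigr).
\end{equation}

The open set $\{\omega\neq0\}$ is nonempty because $\omega$ is not exact. On this set, put $\nu=\omega/|\omega|$. Then $a^\alpha=s^\alpha\nu$, with $s^\alpha\in W^{1,2}_{\mathrm{loc}}$ and $\sum_\alpha(s^\alpha)^2=1$. Multiply \eqref{eq:nablaa} by $s^\alpha$ and sum over $\alpha$. Since $\sum_\alpha s^\alpha\,\ud s^\alpha=0$, we get
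\[
\nabla\nu=\frac{|\omega|}2(\nu\otimes\nu-g),\qquad\text{hence}\qquad\Div\nu=-\frac32|\omega| .
\]
These identities hold at every point of the set, because $\nu$ is smooth there. Equation \eqref{eq:riccati} becomes
\[
\frac{R_g}6=\ip{\ud|\omega|}{\nu}-\frac12|\omega|^2 .
\]
At a maximum point of $|\omega|$, the right-hand side is negative. This contradicts $R_g>0$.
\end{proof}

\section{Schottky examples}\label{sec:examples}

The following lemma is a conformally flat instance of Kobayashi's long-neck construction \cite{Kobayashi}.

\begin{lemma}\label{lem:schottky}
Let $m\geq3$ and $k\geq1$. There are locally conformally flat metrics $g_\ell$ on the connected sum $M_k^m$ of $k$ copies of $\ms^1\times\ms^{m-1}$ such that
\[
Y(M_k^m,[g_\ell])\longrightarrow Y(\ms^m)\qquad\text{as }\ell\to\infty .
\]
Each $(M_k^m,[g_\ell])$ is the conformal infinity of a convex cocompact hyperbolic $(m+1)$-manifold that is homotopy equivalent to a wedge of $k$ circles.
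\end{lemma}

\begin{proof}
Remove $2k$ points from $\ms^m$. Choose a conformal metric that equals $|x|^{-2}|\ud x|^2$ near each puncture, in a stereographic coordinate $x$ centered there. The result is a compact core $K$ with $2k$ half-cylinders $[0,\infty)\times\ms^{m-1}$ attached. Cut the cylinders at height $2\ell$, and glue them in pairs by isometries so as to obtain an orientable manifold. This defines $(M_k^m,g_\ell)$.

The gluing maps extend to M\"obius transformations that pair $2k$ disjoint round balls. They generate a classical Schottky group, whose quotient of hyperbolic $(m+1)$-space is the required filling.

Let $q=2m/(m-2)$ and $c_m=4(m-1)/(m-2)$, and write
\[
\mathcal E(u)=\int\bigl(c_m|\ud u|^2+Ru^2\bigr)
\]
for the Yamabe energy of $g_\ell$. Put
\[
\vartheta=\frac\pi2\min\Bigl\{\frac{\operatorname{dist}(\cdot,K)}\ell,1\Bigr\},\qquad
\chi_1=\cos\vartheta,\qquad\chi_2=\sin\vartheta .
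\]
The support of each $\chi_i$ has a neighborhood that embeds conformally in $\ms^m$. Hence
\begin{align*}
\mathcal E(u)+c_m\int|\ud\vartheta|^2u^2
&=\mathcal E(\chi_1u)+\mathcal E(\chi_2u)\\
&\geq Y(\ms^m)\bigl(\|\chi_1^2u^2\|_{L^{q/2}}+\|\chi_2^2u^2\|_{L^{q/2}}\bigr)\\
&\geq Y(\ms^m)\|u\|_{L^q}^2 .
\end{align*}
We have $|\ud\vartheta|\leq C/\ell$, and $\ud\vartheta$ is supported in a set of volume at most $C\ell$. By H\"older's inequality,
\[
\int|\ud\vartheta|^2u^2\leq C\ell^{2/m-2}\|u\|_{L^q}^2 .
\]
So $Y(M_k^m,[g_\ell])\geq Y(\ms^m)-C\ell^{2/m-2}$. Aubin's inequality $Y\leq Y(\ms^m)$ completes the proof.
\end{proof}

For $m=4$, we have $\chi(M_k^4)=2-2k$ and $Y(\ms^4)^2=384\pi^2$. Formula \eqref{eq:CGB} then gives
\begin{equation}\label{eq:limit}
\frac1{Y(M_k^4,[g_\ell])^2}\int_{M_k^4}Q_{g_\ell}\,\ud v_{g_\ell}
=\frac{16\pi^2(1-k)}{Y(M_k^4,[g_\ell])^2}\longrightarrow\frac{1-k}{24}.
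\end{equation}

\section{Proofs of the main results and further remarks}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\pi:M'\to M$ be a finite cover with $b_1(M')\geq2$, possibly the identity. Let $F$ be the bundle whose fiber at $x$ is the space of real functions on $\pi^{-1}(x)$. It is a flat Euclidean bundle, and $H^j(M;F)=H^j(M';\mr)$. Therefore
\[
\dim H^1(M;F)\geq2>1=\dim H^0(M;F).
\]
Theorem \ref{thm:general}, with $G$ trivial, gives \eqref{eq:main}. Optimality follows from \eqref{eq:limit} with $k=2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pinch}]
Taking $\varphi=1$ in \eqref{eq:Y} shows that $Y\leq\|R_g\|_{L^2}$. Hence, by \eqref{eq:Q},
\[
\int_MQ_g\dv\geq\frac{Y^2}{24}-\frac12\int_M|E_g|^2\dv\geq-\frac{Y^2}{24}.
\]
The conclusion follows from Theorem \ref{thm:main}, since $b_1$ does not decrease under finite covers. For a Yamabe metric, the first inequality above is an equality. So, by \eqref{eq:limit}, the Yamabe metrics of $(M_2^4,[g_\ell])$ satisfy $Y^{-2}\int|E|^2\to1/6$.
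\end{proof}

For Theorem \ref{thm:PE}, we use two known results. The first is Anderson's formula \cite{Anderson}:
\begin{equation}\label{eq:anderson}
8\pi^2\chi(X)=\frac14\int_X|W_{g_+}|^2\,\ud v_{g_+}+6V(X,g_+).
\end{equation}
To state the second, let $\bar g$ be a compactification of $g_+$ with totally geodesic boundary. Escobar's type-I Yamabe constant $Y_1(\overline X)$ is the infimum of the quotient in \eqref{eq:Y} over functions on $(\overline X,\bar g)$, with no boundary condition. For the hemisphere, $Y_1(\ms^4_+)^2=192\pi^2$. Wu \cite{Wu} proved that if $Y(\partial X)>0$, then
\begin{equation}\label{eq:wu}
\frac{Y_1(\overline X)}{Y_1(\ms^4_+)}\geq\Bigl(\frac{Y(\partial X)}{Y(\ms^3)}\Bigr)^{3/4}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:PE}]
Choose a geodesic defining function $r$. Near the boundary,
\[
\bar g=r^2g_+=\ud r^2+g_r,
\]
where $g_r$ is smooth in $r$ and $\partial_rg_r=0$ at $r=0$; see \cite{Graham}. So $\bar g$ extends to a $C^2$ metric on the double $M$ of $\overline X$, invariant under the reflection group $G=\mathbb Z_2$. We have
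\[
b_1^G(\mr)=b_1(X)\geq2,\qquad\chi(M)=2\chi(X),\qquad Y_G(\bar g)=\sqrt2\,Y_1(\overline X).
\]
The last quantity is positive by \eqref{eq:wu}.

Approximate $\bar g$ in $C^2$ by smooth $G$-invariant metrics $g_j$. Then $Y_G(g_j)\to Y_G(\bar g)$. By \eqref{eq:CGB}, \eqref{eq:anderson} and the conformal invariance of the Weyl energy,
\[
\int_MQ_{g_j}\,\ud v_{g_j}\longrightarrow
16\pi^2\chi(X)-\frac12\int_X|W_{g_+}|^2\,\ud v_{g_+}=12V(X,g_+).
\]
Apply Theorem \ref{thm:general} to $g_j$ with $F=\mr$, and let $j\to\infty$. This gives
\[
V(X,g_+)\leq-\frac1{144}Y_1(\overline X)^2 .
\]
Inequality \eqref{eq:PE} now follows from \eqref{eq:wu}.

Finally, consider the hyperbolic manifolds of Lemma \ref{lem:schottky} with $m=3$ and $k=2$. They have $b_1=2$ and $\chi=-1$, so $V=-4\pi^2/3$ by \eqref{eq:anderson}. Their conformal infinities satisfy $Y(\partial X)\to Y(\ms^3)$. Hence the constant in \eqref{eq:PE} is optimal.
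\end{proof}

We close with the part of the problem that remains open. Theorem \ref{thm:main} and \eqref{eq:limit} give
\[
\frac{1-k}{24}\leq\mu_k\leq-\frac1{24}\qquad\text{for }k\geq2,
\]
and \eqref{eq:GKS} gives a better upper bound for large $k$. The lower bound is now known to be the true value for $k=0,1,2$. It is natural to expect the same for every $k$. Equivalently, \eqref{eq:GKS} should hold with $9e^2$ replaced by $1$:
\[
\int_MQ_g\dv\leq\frac{1-b_1(M)}{24}\,Y(M,[g])^2\qquad\text{whenever }Y(M,[g])>0 .
\]
This would be a four-dimensional counterpart of the formula for surfaces with which we began. Our argument uses only one solution of $N(a)=0$, and it does not prove this inequality when $b_1(M)\geq3$.

\begin{thebibliography}{99}

\bibitem{Anderson}
M.~T. Anderson, \emph{$L^2$ curvature and volume renormalization of AHE metrics on 4-manifolds}, Math. Res. Lett. \textbf{8} (2001), 171--188.

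\bibitem{BC}
V.~Bour and G.~Carron, \emph{Optimal integral pinching results}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015), 41--70.

\bibitem{CCW}
S.-C. Chang, J.-T. Chen and S.~W. Wei, \emph{Liouville properties for $p$-harmonic maps with finite $q$-energy}, Trans. Amer. Math. Soc. \textbf{368} (2016), 787--825.

\bibitem{CGY}
S.-Y.~A. Chang, M.~J. Gursky and P.~C. Yang, \emph{An equation of Monge--Amp\`ere type in conformal geometry, and four-manifolds of positive Ricci curvature}, Ann. of Math. \textbf{155} (2002), 709--787.

\bibitem{CQY}
S.-Y.~A. Chang, J.~Qing and P.~Yang, \emph{On the topology of conformally compact Einstein 4-manifolds}, Contemp. Math. \textbf{350} (2004), 49--61.

\bibitem{Cordes}
H.~O. Cordes, \emph{Zero order a priori estimates for solutions of elliptic differential equations}, Proc. Sympos. Pure Math. \textbf{4} (1961), 157--166.

\bibitem{GMM}
A.~Gastel, K.~Mazowiecka and M.~Mi\'skiewicz, \emph{Vectorial Kato inequality for $p$-harmonic maps with optimal constant}, arXiv:2503.05038.

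\bibitem{Graham}
C.~R. Graham, \emph{Volume and area renormalizations for conformally compact Einstein metrics}, Rend. Circ. Mat. Palermo (2) Suppl. \textbf{63} (2000), 31--42.

\bibitem{Gursky}
M.~J. Gursky, \emph{The Weyl functional, de Rham cohomology, and K\"ahler--Einstein metrics}, Ann. of Math. \textbf{148} (1998), 315--337.

\bibitem{GKS}
M.~J. Gursky, C.~L. Kelleher and J.~Streets, \emph{Index-energy estimates for Yang--Mills connections and Einstein metrics}, Comm. Math. Phys. \textbf{376} (2020), 117--143.

\bibitem{HY}
F.~Hang and P.~C. Yang, \emph{Sign of Green's function of Paneitz operators and the $Q$ curvature}, Int. Math. Res. Not. (2015), 9775--9791.

\bibitem{Kobayashi}
O.~Kobayashi, \emph{Scalar curvature of a metric with unit volume}, Math. Ann. \textbf{279} (1987), 253--265.

\bibitem{Li}
M.~Li, \emph{Fundamental group and $Q$-curvature on open four-manifolds}, arXiv:2611.19234.

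\bibitem{Trudinger}
N.~S. Trudinger, \emph{Remarks concerning the conformal deformation of Riemannian structures on compact manifolds}, Ann. Scuola Norm. Sup. Pisa \textbf{22} (1968), 265--274.

\bibitem{WW}
G.~Wang and W.~Wei, \emph{Sharp integral Ricci pinching on manifolds with positive total scalar curvature}, arXiv:2611.29866.

\bibitem{Wu}
N.~Wu, \emph{A sharp relative comparison inequality for conformal fillings of Poincar\'e--Einstein manifolds}, arXiv:2607.13742.

\end{thebibliography}

\end{document}
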